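\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{On the uniqueness of the limit of the Ericksen--Leslie flow with unequal Frank constants}
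\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the general Ericksen--Leslie system on the flat two-torus, with Leslie stress and Oseen--Frank energy, has a unique limit at time infinity. Every finite energy solution has finite length, and its director converges in $L^2$ to a single smooth equilibrium. Nothing is assumed about the size of the data or about the number, orientation or nondegeneracy of the bubbles. The bend constant is arbitrary, and the splay and twist constants may differ by any factor below $17+12\sqrt2\approx 33.97$. The main step is a gradient inequality that holds across all bubble trees and does not use conformal invariance. As a consequence, the Oseen--Frank energy has finitely many critical values below any given level.
\end{abstract}

\section{Introduction}

The continuum theory of nematic liquid crystals goes back to Ericksen \cite{Er} and Leslie \cite{Le}. Its unknowns are a velocity $u$, a pressure $P$ and a unit vector $d$, the director, which records the mean orientation of the molecules. We work on a flat torus $\T^2$, with $u\in\R^2$ and $d\in\Sp^2\subset\R^3$ independent of $x_3$. Distortions of $d$ cost the Oseen--Frank energy $E(d)=\int_{\T^2}W(d,\nabla d)$, where
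\[
2W=k_1(\dv d)^2+k_2(d\cdot\curl d)^2+k_3|d\times\curl d|^2+k_0\big({\rm tr}(\nabla d)^2-(\dv d)^2\big).
\]
The positive numbers $k_1,k_2,k_3$ are the splay, twist and bend constants. The last term integrates to zero. We take $k_0=\min(k_1,k_2,k_3)$, so that $2W(d,p)\ge k_0|p|^2$. The molecular field $h=h(d)$ is the component of $\dv W_p-W_d$ tangent to $\Sp^2$, and $d$ is an \emph{equilibrium} if $h(d)=0$. The Ericksen--Leslie system is
\begin{equation}\label{EL}
\begin{cases}
u_t+u\cdot\nabla u+\nabla P=\dv\big(\sigma^L-(\nabla d)^TW_p\big),\\
\dv u=0,\\
\gamma_1(d_t+u\cdot\nabla d-\mathsf Sd)+\gamma_2\big(\mathsf Dd-(d\cdot\mathsf Dd)d\big)=h .
\end{cases}
\end{equation}
Here $\mathsf D$ and $\mathsf S$ are the symmetric and skew parts of $\nabla u$, $\gamma_1>0$, and $\sigma^L$ is Leslie's viscous stress. We write $\|\cdot\|$ for the $L^2(\T^2)$ norm of a field on $\T^2$. Under the usual dissipativity conditions on the Leslie coefficients (see \cite{WW}), the total energy $\cE=\frac12\|u\|^2+E(d)$ satisfies
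\begin{equation}\label{law}
\cE(t)+c_0\int_s^t\big(\|\nabla u\|^2+\|h\|^2\big)\le\cE(s)
\end{equation}
for some $c_0>0$. After a Galilean transformation, $u$ has zero average.

\begin{definition}
A \emph{finite energy solution} is a global weak solution of \eqref{EL} with $u\in L^\infty_tL^2_x\cap L^2_tH^1_x$ of zero average, $d\in L^\infty_tH^1_x$ and $d(t)\in H^2$ for almost every $t$, such that \eqref{law} holds for all $s<t$ outside a null set.
\end{definition}

Global solutions that are smooth away from finitely many times were constructed by Lin, Lin and Wang \cite{LLW} for the simplified system, in which the Frank constants are equal and the Leslie stress is Newtonian. Unequal constants and general stresses were treated in \cite{HX,HLW,WW}, and uniqueness in \cite{LTX}. These last four papers are written for $\R^2$. Nothing below depends on how the periodic solution is obtained.

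The energy law gives convergence of $d(t)$ only along sequences of times, and energy may concentrate in bubbles along such sequences. Equilibria come in continua, so the limit could depend on the sequence. In the absence of concentration this is ruled out by the method of Simon \cite{Si}; see \cite{WXL} for the Ginzburg--Landau version of \eqref{EL}. Wang and Xu \cite{WX} studied the question in the presence of bubbles. For the simplified system on $\Sp^2$ they proved that the limit is unique if the weak limit and all the bubbles have the same orientation, following Topping's work \cite{T97} on the harmonic map flow. For the Dirichlet energy, gradient inequalities near bubble trees were later obtained for maps between two-spheres \cite{T04,Wa} and for simple or isolated bubbles \cite{MRS,RWW}; see also \cite{LEF} on the finiteness of energies near a two-sphere bubble tree. These results concern conformally invariant energies. With unequal Frank constants there is no conformal invariance, no splitting of the energy into holomorphic and antiholomorphic parts, and no classification of bubbles.

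The aim of this paper is to prove uniqueness of the limit for the full system \eqref{EL}, for arbitrary data and arbitrary bubbling. Our only assumption on the Frank constants is
\begin{equation}\label{ratio}
\max\Big(\frac{k_1}{k_2},\frac{k_2}{k_1}\Big)<17+12\sqrt2 .
\end{equation}
For common nematics this ratio is about two.

The proof reduces the energy near a bubble tree to a function of finitely many parameters and of the lengths $L_j$ of the necks. This function is not analytic in $e^{-L_j}$. Its expansion contains powers of $L_j$, and the coefficient of order $n$ is only bounded by $e^{Cn^2\log n}$. Optimal truncation therefore leaves an error of size $e^{-L^{2-o(1)}}$. On the other hand, a neck can be given a complex length in a sector whose opening is determined by the anisotropy. Condition \eqref{ratio} says exactly that the opening we obtain exceeds $\pi/2$. In such a sector no nonzero holomorphic function is as small as the truncation error, and this takes the place of analyticity.

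The use of the Phragm\'en--Lindel\"of principle for divergent expansions comes from Ilyashenko's work on limit cycles \cite{Il}. It has been developed in several variables in \cite{KRS} and \cite{OA}. Our elimination procedure follows Denef and van den Dries \cite{DD}, and the passage from finiteness to a gradient inequality is Kurdyka's \cite{Ku}. We borrow these ideas but prove the statements that we need. We do not know whether \eqref{ratio} can be removed. We obtain no rate of convergence, and we do not prove that the positions of the bubbles converge.

The paper is organized as follows. In \S2 we state the main Theorem \ref{main} and deduce it from the gradient inequality, Theorem \ref{KL}. In \S3 we prove a finiteness theorem for functions with divergent expansions. In \S4 we show that necks are described by such functions. In \S5 we carry out the reduction and prove Theorem \ref{KL}.

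\section{Uniform limit in $L^2(\T^2)$}

Condition \eqref{ratio} is assumed from now on.

\begin{theorem}\label{main}
Let $(u,d)$ be a finite energy solution of \eqref{EL} with $\cE\le E_0$. Then:
\begin{itemize}
\item[(i)] there is $C$, depending only on $E_0$, $c_0$, the torus and the coefficients, such that
\[
\int_0^\infty\big(\|u\|_{H^1}+\|h(d)\|+\|d_t\|_{L^1}\big)\,dt\le C;
\]
\item[(ii)] there is an equilibrium $d_\infty\in C^\infty(\T^2,\Sp^2)$ such that, as $t\to\infty$, $d(t)\to d_\infty$ weakly in $H^1$ and strongly in $L^p$ for every $p<\infty$;
\item[(iii)] the limit of $\cE(t)$ lies in a finite set that depends only on $E_0$, the torus and the Frank constants.
\end{itemize}
\end{theorem}

The key estimate is the following inequality of Kurdyka--\L ojasiewicz type. It holds for all maps, without any closeness to a given equilibrium.

\begin{theorem}\label{KL}
For every $E_0$ there is an integrable Borel function $\psi:[0,E_0]\to(0,\infty]$, infinite at only finitely many points, with the following property. If $d\in H^2(\T^2,\Sp^2)$, $e\in[0,E_0]$ and $\eps>0$ satisfy $\|h(d)\|\le\eps$ and $|E(d)-e|\le\eps^2$, then $\eps\,\psi(e)\ge1$.
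\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Put $\mathcal D=\|\nabla u\|^2+\|h\|^2$. By Poincar\'e's inequality $|\cE-E(d)|\le C\mathcal D$. Theorem \ref{KL}, with $e=\cE(t)$ and $\eps=C\sqrt{\mathcal D}$, gives
\[
\sqrt{\mathcal D}\le C\,\mathcal D\,\psi(\cE)\quad\text{for almost every }t.
\]
By \eqref{law}, the measure $c_0\mathcal D\,dt$ gives mass at most $|I|$ to $\{t:\cE(t)\in I\}$, for every interval $I$. Its image under $\cE$ is thus dominated by Lebesgue measure, and
\[
\int_0^\infty\sqrt{\mathcal D}\,dt\le C\int_0^{E_0}\psi(e)\,de .
\]
The third equation in \eqref{EL} gives $\|d_t\|_{L^1}\le C\sqrt{\mathcal D}$, which proves (i).

Hence $d(t)$ converges in $L^1$. It is bounded in $H^1\cap L^\infty$, so it converges as stated in (ii). Along some sequence of times $\mathcal D\to0$, and the limit is a smooth equilibrium by Lemma \ref{tree} below. Along the same sequence $E(d(t))$ tends to $e_\infty=\lim\cE$. Theorem \ref{KL} then applies to $e_\infty$ with every $\eps>0$, so $\psi(e_\infty)=\infty$. This gives (iii).
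\end{proof}

The proof used only \eqref{law} and the bound on $d_t$. It therefore also covers the simplified system and the Oseen--Frank gradient flow $d_t=h(d)$. Letting $\eps\to0$ in Theorem \ref{KL}, we also obtain a static result.

\begin{corollary}
Below any given level, the Oseen--Frank energy takes only finitely many values on equilibria in $H^2(\T^2,\Sp^2)$.
\end{corollary}

\section{Finiteness for systems of neck functions}

Write $\Sigma(\omega,R)=\{L\in\C:|\arg L|<\omega,\ \re L>R\}$. Fix $\pi/4<\omega<\omega_1<\pi/2$ and $0<\alpha<1$ with $(1+\alpha)\omega>\pi/2$. Banach spaces are real. Holomorphic functions take values in the complexification and are real at real points. A set of exponents is \emph{discrete} if it meets bounded sets in finite sets.

\begin{definition}\label{neckfn}
A \emph{neck function} is a Banach space valued holomorphic function $N$ on some $\Sigma(\omega_2,R)$, $\omega_2>\omega_1$, with the following property. There are polynomials $P_b$, indexed by a discrete set of $b\ge0$, with $P_0$ constant, and constants $\vartheta<1$, $c,c',C>0$, such that for large $X=\re L$,
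\begin{equation}\label{exp}
\sum_{b\le cX^\alpha}\|P_b(L)\|e^{-\vartheta bX}\le e^{CX},\qquad
\Big\|N(L)-\sum_{b\le cX^\alpha}P_b(L)e^{-bL}\Big\|\le e^{-c'X^{1+\alpha}} .
\end{equation}
\end{definition}

By the first inequality, the second remains true, with a smaller $c'$, if the sum is cut at any lower level comparable to $X^\alpha$. We have $N=N(\infty)+O(e^{-cX})$ with $N(\infty)=P_0$. By Cauchy's estimates, $N'$ is a neck function with $N'(\infty)=0$.

A \emph{box} is a set $\mathcal B=J\times[R,\infty)^m$, where $J\subset\R^n$ is a product of compact intervals and $R>0$. Let $\mathcal A$ be the ring of functions
\[
(\xi,L)\mapsto\Psi\big(\xi,N_1(L_1),\dots,N_m(L_m)\big)
\]
on $\mathcal B$. Here the $N_j$ are neck functions, analytic near $[R,\infty)$, and $\Psi$ is real analytic near the closure of the set of its arguments. This ring is closed under differentiation.

\begin{theorem}\label{finite}
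A system of $n+m+l$ equations in $(\xi,L,\mu)\in\mathcal B\times\R^l$, polynomial in $(L,\mu)$ with coefficients in $\mathcal A$, has only finitely many solutions at which its Jacobian is nonzero.
\end{theorem}

We shall place a hypothetical infinite sequence of solutions in a structure in which every nonzero function has a leading term. Fix a nonprincipal ultrafilter on the integers $\nu$. Limits of sequences and the words ``almost all'' refer to it.

A \emph{frame} has the following data. First, there are points $\tau^\nu\in\R^k$ and a filter base of connected open sets $U\subset\C^k$, called \emph{cells}, such that $U\cap\R^k$ is connected and contains almost all $\tau^\nu$. A \emph{germ} is a holomorphic function on some cell. Limits of germs are taken along the cells, while $\ll$, $\lesssim$, $\asymp$ compare absolute values along $\tau^\nu$. Second, there is a group $\cM$ of \emph{monomials} $e^\phi$, where $\phi$ runs over a $\mathbb Q$-vector space of scalar germs, and there is a scalar germ $\Lambda$ comparable to a monomial. Third, for each Banach space $Y$ there is a set $\cO(Y)$ of $Y$-valued germs. We require:
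\begin{itemize}
\item[(F1)] Every element of $\cO(Y)$ has a limit. These sets contain the constants. They are closed under forming pairs and under composition with real analytic maps defined near the limit.
\item[(F2)] For $\fm\in\cM$, either $\fm$ or $1/\fm$ is in $\cO(\R)$. Every nonzero $f\in\cO(Y)$ equals $\fm g$ with $\fm\in\cM$, $g\in\cO(Y)$ and $\lim g\ne0$.
\item[(F3)] Let $\fn_0,\dots,\fn_p$ be monomials with $1\ll\fn_0$, $\Lambda\lesssim\fn_0$ and $1\lesssim\fn_i\lesssim\fn_0$. Let $\eps>0$, let $U$ be a cell on which their logarithms are defined, and let $g\not\equiv0$ be analytic on $U\cap\R^k$. Then there is a holomorphic curve $\Gamma:\Sigma(\omega,R)\to U$, for some $R$, with $g\circ\Gamma\not\equiv0$ on the real axis and
\[
|\log\fn_0(\Gamma(t))-\log t|<\eps,\qquad|\im\log\fn_i(\Gamma(t))|<\omega+\eps .
\]
\end{itemize}
The trivial frame has $k=0$, $\cM=\{1\}$, $\Lambda=1$ and $\cO(Y)=Y$. All our other frames will contain an unbounded monomial.

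Put $\cV(Y)=\cM\cdot\cO(Y)$ and $\cK=\cV(\R)$. By (F1) and (F2), $\cK$ is an ordered field and $\cV(Y)$ is a vector space over it. An element that vanishes at almost all $\tau^\nu$ is zero, and one that is bounded along $\tau^\nu$ lies in $\cO(Y)$.

The field $\cK[i]$ is algebraically closed. Indeed, given a monic polynomial of degree at least two, translate the variable to remove the second coefficient. Unless all lower coefficients now vanish, rescale by a monomial so that they are bounded and do not all tend to zero. The limit polynomial has two distinct roots. Its factorization into coprime factors extends analytically to nearby polynomials, and we conclude by (F1) and induction on the degree.

We write $Y\{r\}$ for the Banach space of $Y$-valued power series that converge absolutely on a closed polydisc, which we shrink when necessary. Substitution and Weierstrass division are analytic operations on these spaces, so (F1) applies to them.

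\begin{lemma}\label{addvar}
Let $T^\nu$ be real numbers with $|T^\nu-\Theta(\tau^\nu)|\to\infty$ for every $\Theta\in\cK$. Then the frame extends to a frame with one more coordinate and the same $\Lambda$, whose field contains an element $T$ with the values $T^\nu$. The new monomials are old ones times rational powers of one element $\pm(T-\Theta)$, $\Theta\in\cK$.
\end{lemma}

\begin{proof}
\emph{Case 1: for some $\Theta\in\cK$, the sequence $S^\nu=|T^\nu-\Theta(\tau^\nu)|$ is comparable to no monomial.} Take $\log S$ as the new coordinate, $T=\Theta\pm S$, and $\cM S^{\mathbb Q}$ as the new monomials. For old monomials $\fm'\ll S\ll\fm$ and $n\ge1$ put
\[
r_1=(S/\fm)^{1/n},\qquad r_2=(\fm'/S)^{1/n},
\]
with $r_1=0$ if there is no such $\fm$. The new cells are $\{\tau\in U,\ |r_1|,|r_2|<\eps\}$, with $U$ so small that $|r_1r_2|<\eps^2$ on it. The new $\cO(Y)$ consists of the germs $\Psi(f,r_1,r_2)$, with $f$ in an old space $\cO(Y')$ and $\Psi$ analytic. Finitely many pairs $(r_1,r_2)$ can be expressed through a single pair by taking powers and multiplying by bounded old monomials. This gives (F1).

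Since $r_1r_2\in\cO(\R)$, such a germ equals $g_1(r_1)+r_2g_2(r_2)$ with $g_i\in\cO(Y\{r\})$. A nonzero $g_i$ is a monomial times a series whose limit has some finite order $j$. Write that series as $\sum_{l<j}a_lr^l+r^jg(r)$, where $\lim g(0)\ne0$, and apply (F2) to the $a_l$. The germ becomes a finite sum of terms, each a monomial times a germ with nonzero limit, and the powers of $S$ in these monomials are distinct. One monomial therefore dominates, which gives (F2).

If $k=0$, then $\fn_i=S^{\rho_i}$ with $0\le\rho_i\le\rho_0$, and (F3) holds with $\log S=\rho_0^{-1}\log t$. Otherwise, the finitely many order relations in (F3) and in the definition of the cell persist when $S$ is replaced by an old monomial $\mathfrak s$ with $\fm'\ll\mathfrak s\ll\fm$, for suitable $\fm'\ll S\ll\fm$. Such an $\mathfrak s$ exists: take $\sqrt{\fm\fm'}$, or $\fm'$ times an unbounded monomial if there is no $\fm$. Over a small old cell, the sections $S=c\,\mathfrak s$, $1\le c\le2$, lie in the given cell and fill a set of real points with interior. Choose one on which $g\not\equiv0$, apply the old (F3) on it, and rescale $t$.

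\emph{Case 2: every $T^\nu-\Theta(\tau^\nu)$ is comparable to a monomial.} Keep $\cM$, and take $T$ as the new coordinate. Call $r=(T-\Theta)/\fm$ \emph{small} if its values along the sequence tend to zero. Of two small coordinates, one is an affine function of the other with coefficients in $\cO(\R)$. The new cells are $\{\tau\in U,\ |r|<\eps\}$, and the new $\cO(Y)$ consists of the germs $g(r)$ with $g\in\cO(Y\{r\})$ and $r$ small. Then (F1) is clear, and (F3) follows as before from the sections $r={\rm const}$.

For (F2), note that each $T-\Theta$ equals $\fm(c+r')$ with $c\ne0$ and $r'$ small. Every nonzero polynomial in $T$ over $\cK$ is a product of linear factors and sums of two squares. Hence it is a monomial times a unit, that is, a germ in $\cO(\R)$ with nonzero limit.

Now let $g\ne0$. We may assume that $\lim g$ is nonzero, of order $j$. Choose a linear functional $\ell$ such that $\lim\ell g$ has order $j$, and let $p_0$ be the Weierstrass polynomial of $\ell g$. Division gives
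\[
g=p_0\,e_0+\sum_{l<j}a_lr^l,\qquad\ell a_l=0,\quad\lim\ell e_0(0)\ne0 .
\]
By (F2) and Gaussian elimination, the $\cK$-span of the $a_l$ has a basis $e_1,\dots,e_p\in\cO(Y)$ with linearly independent limits. Thus $g=\sum_{i\ge0}p_i(r)e_i$, with polynomials $p_i$ over $\cK$, and the limits of $e_0,\dots,e_p$ are linearly independent. Dividing by the largest of the monomials attached to the $p_i$ leaves a germ with nonzero limit.
\end{proof}

\begin{lemma}\label{addexp}
Let $T\in\cK$ be positive, with $1\ll T$, $\Lambda\lesssim T$ and $\lim T^{-1}\log|\fm|=0$ for all $\fm\in\cM$. Restrict each cell to the component of $\{|\arg T|<\omega_1\}$ containing its real points, and put $X=\re T$. Let $\cO'(Y)$ consist of the germs $f$ with the following property. There are $f_a\in\cV(Y)$, indexed by a discrete set of $a\ge0$ and all holomorphic on one cell, with $f_0\in\cO(Y)$, such that on this cell
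\begin{equation}\label{exp2}
\sum_{a\le cX^\alpha}\|f_a\|e^{-\vartheta aX}\le e^{CX},\qquad
\Big\|f-\sum_{a\le cX^\alpha}f_ae^{-aT}\Big\|\le e^{-c'X^{1+\alpha}}
\end{equation}
for some $\vartheta<1$ and $c,c',C>0$. Then the sets $\cO'(Y)$, the monomials $\cM e^{\R T}$ and $\Lambda'=T$ form a frame.
\end{lemma}

\begin{proof}
Each single $f_a$ is $e^{o(X)}$. Separating finitely many terms from the rest, we find that for $\vartheta<\vartheta'<1$,
\[
\sum_{0<a\le cX^\alpha}\|f_a\|e^{-\vartheta'aX}\to0 .
\]
In particular $\lim f=\lim f_0$. If $\Psi$ is analytic near this limit, substitute the truncated sum into the Taylor series of $\Psi$ at $f_0$. The result is a series $\sum g_ae^{-aT}$ with $\sum\|g_a\|e^{-\vartheta'aX}\le C$. For $a\le cX^\alpha$ the $g_a$ are the coefficients of the formal composition. They lie in $\cV$ and are holomorphic on a common cell. The remaining terms add up to at most $Ce^{-(1-\vartheta')cX^{1+\alpha}}$. This proves (F1).

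If some coefficient is nonzero, let $f_a=\fm g$, with $\lim g\ne0$, be the first one. Then $f/(\fm e^{-aT})$ satisfies \eqref{exp2} and has a nonzero limit. If all coefficients are zero as germs, they vanish on the whole connected cell, and $\|f\|\le e^{-c'X^{1+\alpha}}$ there. Suppose $f\not\equiv0$. The old (F3), after a rescaling of $t$, gives a curve with $|T(\Gamma(t))/t-1|<\eps$ and $f\circ\Gamma\not\equiv0$. This curve lies in the new cell, so $\|f(\Gamma(t))\|\le e^{-c|t|^{1+\alpha}}$ on $\Sigma(\omega,R)$. Since $(1+\alpha)\omega>\pi/2$, this contradicts the Phragm\'en--Lindel\"of principle. Thus (F2) holds.

For (F3), write $\fn_i=\fm_ie^{a_iT}$, so that $0\le a_i\le a_0$. If $a_0=0$, apply the old (F3), adding the monomial of $T$ to the list so that the curve stays in the new cell. If $a_0>0$, take an old curve with $|T(\Gamma(t))/t-1|<\eps$, in a cell where $|\log|\fm_i||<\eps|T|$. Interior estimates for harmonic functions give
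\[
\frac d{dt}\log\fn_i(\Gamma(t))=a_i+O(\eps)\quad\text{on }\Sigma(\omega/2,2R).
\]
So $\log\fn_0\circ\Gamma$ is injective there, and its image contains a half-strip $\{\re\zeta>R',\ |\im\zeta|<\omega\}$. Compose $\Gamma$ with its inverse and with $\zeta=\log t$. Along the new curve $\fn_0=t$ and $|\im\log\fn_i|\le(a_i/a_0+O(\eps))\omega$.
\end{proof}

\begin{lemma}\label{null}
Let $f_1,\dots,f_p,g\in\cV(\C\{\zeta_1,\dots,\zeta_n\})$. Suppose that $\zeta^\nu\to0$ and $f_i(\tau^\nu,\zeta^\nu)=0\ne g(\tau^\nu,\zeta^\nu)$ for almost all $\nu$. Then there is $\zeta\in\cK[i]^n$ with limit zero such that $f_i(\zeta)=0\ne g(\zeta)$ in $\cK[i]$.
\end{lemma}

\begin{proof}
We use induction on $n$; the case $n=0$ is clear. By (F2), a linear change of variables and Weierstrass preparation, we may assume that $g$ and the nonzero $f_i$ are monic polynomials in $\zeta_n$. Their lower coefficients are series in $\zeta'=(\zeta_1,\dots,\zeta_{n-1})$ whose limits vanish at the origin. If all $f_i$ are zero, take $\zeta'=0$ and any $\zeta_n$ with limit zero that is not a root of $g$.

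Otherwise, consider the condition that the $f_i$ have a common root which is not a root of $g$. By Chevalley's theorem it is a finite disjunction of systems, each consisting of polynomial equations and one inequation in the coefficients. The same disjunction works over $\C$ and over $\cK[i]$. One of the systems holds at $(\tau^\nu,\zeta'^\nu)$ for almost all $\nu$. The induction hypothesis provides $\zeta'$, and then $\zeta_n$ exists in $\cK[i]$. It has limit zero because it is a root of a monic polynomial whose lower coefficients have limit zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Suppose there is an infinite sequence of distinct solutions. Replace each unbounded $\mu_i$ by its reciprocal and clear denominators. Count the $\mu_i$ and the bounded $L_j$ among the variables $\xi$. We may then assume that $l=0$, $\xi^\nu\to0$ and $L_j^\nu\to\infty$ for every $j$. We have $m\ge1$, since isolated points of a complex analytic set cannot accumulate at an interior point.

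Taking the limiting direction of $L^\nu$, projecting along it, and repeating, we obtain
\[
L^\nu=v_1T_1^\nu+\dots+v_pT_p^\nu+O(1),\qquad v_i\in\R^m,\quad1\ll T_1^\nu\ll\dots\ll T_p^\nu .
\]
Start with the trivial frame, and do the following for $i=1,\dots,p$. If $T_i^\nu-\Theta(\tau^\nu)$ is bounded for some $\Theta\in\cK$, set $T_i=\Theta$. Otherwise adjoin $T_i$ by Lemma \ref{addvar}. Now all monomials satisfy $\log|\fm|=O(|T_{i-1}|+\log|T_i|)$, where $T_0=1$, so we may apply Lemma \ref{addexp} with $T=T_i$.

In the final frame put $L(\tau)=v_0+\sum v_iT_i$, with $v_0\in\R^m$ chosen so that $y^\nu=L^\nu-L(\tau^\nu)\to0$. Given $j$, let $i$ be the last index with $v_{ij}\ne0$. Then $L_j(\tau)=v_{ij}T_i+\Theta$, where $v_{ij}>0$ and $\Theta=o(T_i)$, and each $e^{b\Theta}$ is a constant times an earlier monomial. By \eqref{exp}, the series $y\mapsto N_j(L_j(\tau)+y)$ satisfies \eqref{exp2} with $T=T_i$, exponents $a=bv_{ij}$ and coefficients $P_b(L_j(\tau)+y)e^{-b(\Theta+y)}$. Hence the equations and their Jacobian, evaluated at $(\xi,L(\tau)+y)$, belong to $\cV(\C\{\xi,y\})$.

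Lemma \ref{null} gives germs $\xi(\tau),y(\tau)$ with limit zero such that $(\xi(\tau),L(\tau)+y(\tau))$ is a nondegenerate complex solution for all real $\tau$ in a cell. Such solutions are isolated and the real part of a cell is connected. So $L(\tau)+y(\tau)$ is constant, which contradicts $L(\tau^\nu)\to\infty$.
\end{proof}

For a function $F$ on a box, let $\nabla F$ be its gradient in the coordinates $p=(\xi,1/L_1,\dots,1/L_m)$. Thus $|\nabla F|^2=|\partial_\xi F|^2+\sum L_j^4|\partial_{L_j}F|^2$.

\begin{corollary}\label{valley}
Suppose that the first derivatives of $F$ lie in $\mathcal A$ and that $\partial_{L_j}F=O(e^{-cL_j})$. Let $\tilde F=F+\xi_+^2-\xi_-^2$, with two further variables $\xi_\pm\in[-1,1]$. Then there is an integrable Borel function $\psi_F\ge0$, infinite at only finitely many points, such that $\psi_F(\tilde F)\ge1/|\nabla\tilde F|$ everywhere.
\end{corollary}

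\begin{proof}
In the coordinates $p$, which now include $\xi_\pm$, the function $\tilde F$ extends to a $C^1$ function on a compact cube. On each face, the components of its gradient are polynomials in the finite $L_j$ with coefficients in the corresponding ring $\mathcal A$. Let $\psi_F(e)$ be the maximum of $1/|\nabla\tilde F|$ on $\{\tilde F=e\}$, or zero if this set is empty. This function is upper semicontinuous.

Fix a vector $v$, and let $p_e$ minimize $e^{v\cdot p}|\nabla\tilde F|^2$ on $\{\tilde F=e\}$. Then $\psi_F(e)\le C/|\nabla\tilde F(p_e)|$. By Sard's theorem, almost every $e$ is a regular value on every open face. For such $e$, the point $p_e$ lies in an open face and in the projection of the set $\Gamma$ of $(p,\mu,\mu')$ defined by
\[
d|\nabla\tilde F|^2+|\nabla\tilde F|^2(v\cdot dp-\mu\,d\tilde F)=0,\qquad\mu'\,|d\tilde F|^2\,\chi(p)=1 .
\]
Here $d$ is the differential along the face, and $\chi$ is a polynomial that is positive on the open face and zero on its boundary. For almost every $v$ these equations are regular. Then $\Gamma$ is a smooth curve, closed in Euclidean space, and its projection to $p$ is an immersion because $d\tilde F\ne0$.

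The squared distance from a generic point, and a generic linear function of $p$, are Morse functions on $\Gamma$. Their critical points are nondegenerate solutions of systems covered by Theorem \ref{finite}, so they are finite in number. The first function shows that $\Gamma$ has finitely many components. A basis of functions of the second kind, each bounded and piecewise monotone, shows that the projection of $\Gamma$ has finite length. By the area formula, $\int de/|\nabla\tilde F(p_e)|$ is at most the sum of these lengths over all faces. So $\psi_F$ is integrable.

If $\psi_F(e_0)=\infty$, varying $\xi_+$ shows that $\nabla\tilde F(p_e)\to0$ as $e\downarrow e_0$. Since $\nabla\tilde F\ne0$ on the curves $\Gamma$, the corresponding points leave every compact part of them. Hence $e_0$ is the limit of $\tilde F$ at one of their finitely many ends.
\end{proof}

\section{Expansion along a neck}

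Let $\varrho^2=\max(k_1/k_2,k_2/k_1)$ and $\tan\beta=(\varrho-1)/(2\sqrt\varrho)$. Condition \eqref{ratio} is equivalent to $\beta<\pi/4$. We choose $\beta'>\beta$ and the angles of \S3 so that
\[
\pi/4<\omega<\omega_1<\omega_2<\omega_3<\pi/2-\beta' .
\]

Fix $q_0\in\Sp^2$. Linearize $h$ at the constant map $q_0$. At a frequency $\eta\in\R^2\subset\R^3$, the symbol acting on $T_{q_0}\Sp^2$ has, up to sign, the eigenvalues
\[
k_i|\eta\times q_0|^2+k_3(\eta\cdot q_0)^2,\qquad i=1,2 .
\]
Their ratio lies between $1$ and $k_1/k_2$. After a linear change of variables $M$ in the plane, they are therefore multiples of $\varrho_0\eta_1^2+\eta_2^2$ and $\eta_1^2+\varrho_0\eta_2^2$, with $1\le\varrho_0\le\varrho$.

Use an analytic chart near $q_0$ and cylindrical coordinates $x=x_0+r_0e^{-s}M(\cos\theta,\sin\theta)$. By scale invariance, the energy has a density $\mathsf W$ that does not depend on $s$. For $q$ near $q_0$, the equilibrium equation for $q+w$ is
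\[
\cL w=Q(w).
\]
Here $\cL$ is the linearization at $q$. The nonlinearity $Q$ is a convergent sum of terms $w^\lambda\nabla^2w$ and $w^\lambda\nabla w$ with $|\lambda|\ge1$, and $w^\lambda\nabla w\nabla w$, with coefficients smooth in $\theta$. All constructions below are holomorphic, with uniform bounds, for complex $q$ in a ball $|q-q_0|<\rho_0$. We usually suppress $q$.

\begin{lemma}\label{res}
Let $\mathsf R(\zeta)$ be the inverse of the operator $g\mapsto e^{-\zeta s}\cL(e^{\zeta s}g)$ on $\Sp^1$.
\begin{itemize}
\item[(i)] If $\zeta$ is large and makes an angle at least $(\beta+\beta')/2$ with the real axis, then $\|\mathsf R(\zeta)\|_{L^2\to H^j}\le C|\zeta|^{j-2}$ for $j=0,1,2$.
\item[(ii)] $\mathsf R$ is meromorphic, and $\|\mathsf R(\zeta)\|_{L^2\to H^2}\le e^{C(1+|\zeta|)}\min(1,{\rm dist}(\zeta,\mathbb Z))^{-4}$.
\end{itemize}
\end{lemma}

\begin{proof}
In the radial and angular directions, each of the two quadratic forms is $A\eta_r^2+2A'\eta_r\eta_\theta+A''\eta_\theta^2$, with $AA''-A'^2=\varrho_0$ and $|A'|\le(\varrho_0-1)/2$. For $\eta_r=i\zeta\ne0$ and real $\eta_\theta$, it can vanish only if $\zeta$ makes an angle at most $\beta$ with the real axis. So the operator is elliptic with parameter in the stated region, and (i) is the estimate of Agranovich and Vishik \cite{AV}.

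For (ii), view the equation as a first order system in $\theta$ with four unknowns. Its fundamental matrix is bounded by $e^{C(1+|\zeta|)}$. An eigenvector of the monodromy gives a multivalued homogeneous solution of degree $-\zeta$ on the punctured plane. Its components are annihilated by the determinant of the constant coefficient operator, which is a product of four factors $\partial_2-\lambda\partial_1$ with $\lambda\notin\R$. Apply these factors in turn. The last nonzero function is a multiple of $(x_1+\lambda x_2)^{-\zeta-l}$ for some integer $l$. Hence every eigenvalue of the monodromy is $e^{\pm2\pi i\zeta}$, and Cramer's rule gives (ii).
\end{proof}

Let $G_\pm$ be convolution with $\mathsf K_\pm(s)=\frac1{2\pi i}\int_{\re\zeta=\mp1/2}e^{\zeta s}\mathsf R(\zeta)\,d\zeta$. Then $G_\pm$ inverts $\cL$ on functions of size $e^{\mp\lambda s}$, for any $0<\lambda<1$. Fix $\kappa$ with $1/\kappa$ an even integer, $\kappa\le1/12$, and put
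\[
\varpi(s)=\max(e^{-\kappa s},e^{-\kappa(L-s)}),\qquad G^Lf=G_+(\one_{s<L/2}f)+G_-(\one_{s>L/2}f).
\]
We measure sources in $L^2$ and solutions in $H^2$ on each cylinder $[s,s+1]\times\Sp^1$, divide by $\varpi(s)$, and take the supremum over $s$. In these norms $G^L$ is bounded uniformly in $L$.

By Liouville's theorem, a solution of $\cL w=0$ on the whole cylinder with polynomial growth in $s$ is a constant plus a combination of the columns of the planar fundamental solution. We denote these solutions by $Z(\mathsf c)$, $\mathsf c\in\R^4$. They are affine in $s$, with constant $s$-derivative. The kernel of $G_--G_+$ is the residue at $\zeta=0$, and this operator annihilates $\cL\phi$ whenever $\phi$ has compact support. A partition of unity then shows that, for such $\phi$,
\begin{equation}\label{centre}
\phi=G^L\cL\phi+Z(\mathsf c)(\cdot-L/2),
\end{equation}
where $\mathsf c$ is a fixed bounded linear function of $\phi(\cdot+L/2)\in H^2([-1,1]\times\Sp^1)$.

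The \emph{data} of a neck are $z=(\mathsf c,f_-,f_+)$, where $f_-$ is a source on $s<0$ and $f_+$ is a source on $s>L$. After translating $f_+$, they lie in a space independent of $L$. For small $z$, the contraction principle solves
\begin{equation}\label{neck}
w=G^L\big(f_-+f_++\one_{[0,L]}Q(w)\big)+e^{-\kappa L}Z(\mathsf c)(\cdot-L/2),
\end{equation}
with $\|w\|\le C\|z\|$. Define the \emph{output}
\[
N_L(q,z)=\big((w-G_+f_-)|_{s<0},\ (w-G_-f_+)|_{s>L}\big).
\]
It also lies in a space independent of $L$, and
\begin{equation}\label{smallout}
\|N_L(q,z)\|\le C\|z\|^2+Ce^{-\kappa L/2}\|z\| .
\end{equation}

\begin{proposition}\label{neckprop}
For small $\rho$, the map $L\mapsto N_L$ is a neck function with values in the space of bounded holomorphic maps on $\{|q-q_0|<\rho_0,\ \|z\|<\rho\}$.
\end{proposition}

We first continue $N_L$ to complex $L$, and then expand it for very small data.

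\begin{lemma}\label{sector}
$N_L$ extends to a bounded holomorphic function on $\Sigma(\omega_3,R)$.
\end{lemma}

\begin{proof}
Replace the $s$-axis by the broken line formed by $(-\infty,0]$, the segment $[0,L]$ and $L+[0,\infty)$, and use $\re s$ in the weight. Fix $0<\lambda<1$. Bend the contour in $\mathsf K_+$ into two rays from $-\lambda$ that make the angle $\beta'$ with the real axis. By Lemma \ref{res}, this continues $\mathsf K_+(\sigma)$ to the sectors $|\arg(\pm\sigma)|<\omega_3$. There its derivatives of order at most two are bounded on $L^2(\Sp^1)$ by $C_\lambda|\sigma|^{-1}e^{-\lambda\re\sigma}$.

The difference of two points on the broken line lies in these sectors, and its modulus is comparable to the arclength between them. So the kernel defines $G_+$ between different straight pieces, and Hilbert's inequality bounds it at the corners. On the slanted piece itself, after conjugation by $e^{-\lambda s}$, we define $G_+$ by the Fourier multiplier $\mathsf R(-\lambda+ie^{-i\arg L}\eta)$, $\eta\in\R$. This is bounded from $L^2$ to $H^2$ by Lemma \ref{res}. Taking $\lambda=2\kappa$ and $\lambda=\kappa/2$, and treating $G_-$ in the same way, we find that $G^L$ is uniformly bounded in the weighted norms, taken piecewise.

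With $s=L\sigma$, $0\le\sigma\le1$, on the slanted piece, all these operators depend holomorphically on $L$. The same then holds for the solution of \eqref{neck}.
\end{proof}

In the rest of this section $n\ge3$ is an integer, $K=8/\kappa$, and $B$ denotes quantities of the form $(2n)^{Cn}$.

\begin{lemma}\label{atoms}
If $\|z\|\le1/B$ and $L\ge2$ is real, then
\[
\Big\|N_L(z)-\sum_{b\in\kappa\mathbb N_0,\ b\le n/10}e^{-bL}p_b(L)\Big\|\le B\|z\|e^{-nL/20}.
\]
Here $p_b$ is a polynomial of degree at most $2Kb$. Its coefficients are holomorphic in $(q,z)$ and bounded by $B\|z\|$.
\end{lemma}

\begin{proof}
Write $s_-=s$ and $s_+=L-s$. An \emph{atom} of regularity $k\in\{0,1,2\}$ is a function of $L$ and of $(s,\theta)\in[0,L]\times\Sp^1$ of one of three types.
\begin{itemize}
\item[(I)] $e^{-as_--bs_+}s_-^is_+^jg(\theta)$, where $\|g\|_{H^k}\le1$, $a,b\in\kappa\mathbb Z\cap[0,2n]$, $a-b\in\mathbb Z$, and
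\[
i\le2Ka,\qquad j\le2Kb,\qquad i+j\le K(a+b)-8 .
\]
These conditions force $a+b\ge2\kappa$.
\item[(II)] $e^{-bL}L^l\phi(s_\pm,\theta)$, where $b\in\kappa\mathbb Z\cap[0,n/3]$, $l\le2Kb$, and $\phi$ is a function on $[0,\infty)\times\Sp^1$ with $\|\phi\|_{H^k([\sigma,\sigma+1]\times\Sp^1)}\le e^{-(n-2b)\sigma}$.
\item[(III)] Any function whose weighted $H^k$ norm is at most $e^{-nL/8}$.
\end{itemize}
An atom is \emph{good} if $8$ can be replaced by $16$ in (I), or $n-2b$ by $n-2b+\kappa$ in (II). Atoms of type (III) are good. A \emph{combination} is a sum of atoms with coefficients of total absolute value at most $B$.

Atoms of type (I) have size at most $Be^{-(as_-+bs_+)/2}$. The same holds for type (II) in the variable $s_-$, with $a=n-b$, and symmetrically for $s_+$. So all atoms are bounded by $B\varpi$. Any term satisfying this size bound with $a,b\ge n/3$ is $B$ times an atom of type (III); we call it negligible. Derivatives of atoms are combinations of atoms of lower regularity.

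\emph{Step 1: the product of two atoms is a combination of good atoms.} The regularities multiply according to $H^2\cdot H^k\subset H^k$ and $H^1\cdot H^1\subset L^2$.

For two atoms of type (I), the exponents and degrees add. If the resulting $a$ exceeds $2n$, the product is negligible when $b>n/3$. When $b\le n/3$, it is a combination of good atoms of type (II), as one sees by expanding $s_+^j=(L-s)^j$. The case $b>2n$ is symmetric.

Next multiply an atom of type (II) in $s_-$ by an atom of type (I) with exponents $a',b'$. The product has the factor $e^{-(b+b')L}$, degree at most $2K(b+b')$ in $L$, and decay rate $n-2(b+b')+a'+b'$ in $s$. Of the gain $a'+b'\ge2\kappa$, we spend $\kappa$ to absorb the powers of $s$. So the product is a combination of good atoms if $b+b'\le n/3$, and it is negligible otherwise. Two atoms of type (II) at the same end are treated in the same way. At opposite ends their product is negligible, as is any product with a factor of type (III).

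\emph{Step 2: $G^L$ maps good atoms of regularity $0$ to combinations of regularity $2$.} We also show that the restrictions of the image to $s<0$ and $s>L$ are sums of terms $e^{-bL}L^l$, with $l\le2Kb$, times fixed functions of total norm at most $B$, up to an error $O(Be^{-nL/8})$. For type (III) both statements follow from the boundedness of $G^L$.

Consider a source $e^{-bL}L^l\phi(s,\theta)$, cut off at $s=L$, where $b\le n/3$ and $l\le2Kb$. Assume that $\phi$ has size $e^{-\kappa s}$ for $s<0$ and $e^{-(n-2b+\kappa)s}$ for $s>0$. This includes good atoms of type (II) and the data $f_-$. Removing the cutoff and replacing $G^L$ by $G_+$ produces a negligible error. Now move the contour to $\re\zeta=-(n-2b+\kappa/2)$. By Lemma \ref{res}, for $s\ge0$,
\[
G_+\phi=\sum_{1\le k\le n-2b}\ \sum_{i\le3}e^{-ks}s^ig_{k,i}(\theta)+O(Be^{-(n-2b)s}),\qquad\|g_{k,i}\|_{H^2}\le B .
\]
After multiplication by $e^{-bL}L^l$, the remainder is of type (II). Expanding $L^l=(s_-+s_+)^l$, we see that the other terms are of type (I), with exponents $(b+k,b)$, because $l+3\le K(2b+k)-8$. The same formula describes the restriction to $s>L$, and $G_+\phi$ is a fixed function on $s<0$. Sources at the other end are symmetric.

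Finally take a good atom of type (I), say with $a\ge b$. We may assume $b\le n/3$. Expand it in terms $e^{-bL}L^ls^{m}e^{(b-a)s}g$ with $l\le j$. On the whole line, the equation $\cL V=s^me^{(b-a)s}g$ is solved by
\[
{\rm Res}_{\zeta=b-a}\ m!\,(\zeta-b+a)^{-m-1}e^{\zeta s}\mathsf R(\zeta)g .
\]
Summing, we obtain a particular solution $V$ for the atom. It has the same exponents, total degree at most $i+j+4$, and degree at most $j$ in $s_+$. Since $K(a+b)\le2Ka$, it is a combination of type (I).

Let $\chi=1$ on $[0,L]$, with support in $[-1,L+1]$. Our source equals $\cL(\chi V)$ minus two sources supported in $[-1,0]$ and $[L,L+1]$. These are sums of fixed functions times $e^{-bL}L^l$, $l\le2Kb$, and $e^{-aL}L^l$, $l\le2Ka$, respectively. They are either negligible or covered by the previous case. By \eqref{centre}, $G^L\cL(\chi V)-\chi V$ is $e^{-(a+b)L/2}$ times a polynomial in $(L,s)$ of degree at most $i+j+5$. This is a combination of type (I) with both exponents equal to $(a+b)/2\in\kappa\mathbb Z$. The restrictions of these terms to $s<0$ and $s>L$ have the required form.

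\emph{Step 3.} Absolutely convergent sums of atoms of regularity $2$ form a Banach space, normed by the infimum of the sums of the absolute values of the coefficients. The last term of \eqref{neck} lies in this space, with $a=b=\kappa$. By Steps 1 and 2, the right side of \eqref{neck} is a contraction on a ball of radius $B\|z\|$ when $\|z\|\le1/B$, for a suitably larger $B$. Its fixed point is small in the weighted norm, so it is the solution $w$.

Step 2 now expands $N_L(z)$ with error $B\|z\|e^{-nL/8}$. The coefficients with $b<n/8$ are obtained from $N_L$ by successive uniform limits as $L\to\infty$, so they are holomorphic in $(q,z)$. The terms with $b>n/10$ add up to at most $B\|z\|e^{-nL/20}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{neckprop}]
We cut off a piece of length $\ell=C_1n\log(2n)$ at each end, and put $L'=L-2\ell$. The inner neck $[\ell,L-\ell]$ has the same midpoint. It has the sources
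\[
f'_-=f_-+\one_{[0,\ell]}Q(w),\qquad f'_+=f_++\one_{[L-\ell,L]}Q(w).
\]
Translation by $\ell$ multiplies their norms by $e^{-\kappa\ell}$, and the parameter $\mathsf c$ becomes $e^{-2\kappa\ell}\mathsf c$. Let $\tilde N_L$ be the output map $N_{L'}$ of the inner neck, expressed in the original coordinates and weights. By \eqref{smallout}, it has norm at most $\rho/2$ on the ball of radius $3\rho$, if $\rho$ is small and $L'$ is large. If $C_1$ is large, Lemma \ref{atoms} applies on this ball, and gives
\[
\tilde N_L=\sum_{b\le n/10}e^{-bL'}\tilde p_b(L')+O(Be^{-nL'/20}),
\]
with coefficients bounded by $B$ and $\deg\tilde p_b\le2Kb$. In particular $\tilde p_0$ is constant, of norm at most $\rho/2$.

On the end pieces $w=G_\pm f'_\mp+\tilde N_L(\mathsf c,f'_-,f'_+)$. Substituting this into the definition of $f'_\pm$ gives a contraction for $(f'_-,f'_+)$ when $\|z\|<\rho$. This remains so if $\tilde N_L$ is replaced by any holomorphic map of norm less than $\rho$. Therefore
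\[
N_L=\Psi_\ell(\tilde N_L),
\]
where $\Psi_\ell$ is holomorphic on that ball of maps, does not depend on $L$, and is bounded uniformly in $\ell$.

Let $L\in\Sigma(\omega_3,C_2\ell)$ with $C_2$ large, and let $X=\re L$. For $|t|\le e^{-\kappa\re L'/2}$, the nonconstant terms of $\sum t^{b/\kappa}\tilde p_b(L')$ have total norm less than $\rho/4$. Apply $\Psi_\ell$ to this sum and expand in $t$. The Taylor coefficients are polynomials in $L'$, and Cauchy's estimate bounds the coefficient of $t^{b/\kappa}$ by $Ce^{b\re L'/2}$. Setting $t=e^{-\kappa L'}$, we obtain polynomials $P_b$, with $P_0$ constant, such that
\[
\|P_b(L)\|\le Ce^{2bX/3},\qquad\Big\|N_L-\sum_{b\le n/30}P_b(L)e^{-bL}\Big\|\le Ce^{-cnL},
\]
the second inequality being for real $L\ge C_2\ell$. For $b\le n/30$ the $P_b$ do not depend on $n$, by uniqueness of asymptotic expansions.

Given a large $X_0$, take $n=\lfloor X_0^\alpha\rfloor$. Since $\alpha<1$, we have $C_2\ell\le X_0/2$. On the part of $\Sigma(\omega_3,X_0/2)$ where $\re L<2X_0$, the difference above is bounded, by Lemma \ref{sector}. On the real segment it is at most $e^{-cX_0^{1+\alpha}}$. The two-constants theorem gives the same bound, with a smaller $c$, for $\re L=X_0$ and $|\arg L|<\omega_2$. This proves \eqref{exp}, with $\vartheta=3/4$.
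\end{proof}

\section{Reduction near a bubble tree}

\begin{proposition}\label{reduce}
For every $E_0$ there are $\eps_*,C>0$ and finitely many functions $F$ as in Corollary \ref{valley} with the following property. If $d\in H^2(\T^2,\Sp^2)$, $E(d)\le E_0$ and $\|h(d)\|\le\eps$, where $0<\eps\le\eps_*$, then for one of these functions, at some point of its box,
\begin{equation}\label{approx}
|F-E(d)|\le C\eps^2,\qquad|\nabla F|\le C\eps .
\end{equation}
\end{proposition}

We begin with the compactness theory, which follows that of harmonic maps \cite{Pa,QT}. There is $\eps_0>0$ such that, for maps in $H^2$,
\begin{equation}\label{ereg}
\|\nabla^2d\|_{L^2(B_{1/2})}\le C\big(\|\nabla d\|_{L^2(B_1)}+\|h\|_{L^2(B_1)}\big)\quad\text{if }\int_{B_1}|\nabla d|^2\le\eps_0 .
\end{equation}
To see this, test $h$ with $\phi^2\Delta d$ for a cutoff $\phi$, use $d\cdot\Delta d=-|\nabla d|^2$ and the convexity of $W$ in $p$, and absorb $\int\phi^2|\nabla d|^4$ by Ladyzhenskaya's inequality; compare \cite{HX}. If moreover $h(d_\nu)\to0$ in $L^2$, a subsequence converges locally uniformly and in $W^{1,4}_{\rm loc}$. By the equation and linear elliptic estimates, it then converges strongly in $H^2_{\rm loc}$.

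In cylindrical coordinates, define the Pohozaev quantity
\[
\cH(d;s)=\int_{\{s\}\times\Sp^1}\big(\mathsf W-d_s\cdot\mathsf W_{d_s}\big)\,d\theta .
\]
The tensor $W\,{\rm Id}-(\nabla d)^TW_p$ is trace-free and has divergence $-h\cdot\nabla d$. Pairing it with $x-x_0$ over the enclosed ellipse gives
\begin{equation}\label{poho}
|\cH(d;s)|\le Cr_0e^{-s}\|h\|\,\|\nabla d\| .
\end{equation}
On a unit cylinder at $s$, the error in the cylindrical equation has $L^2$ norm at most $Cr_0e^{-s}\|h\|$.

\begin{lemma}\label{decay}
There are $\eps_1\in(0,\eps_0/4)$ and a choice of $\kappa$ with the following property. Suppose $\|h\|(1+\|\nabla d\|)\le1$ and $\int_{B_{r_1}\setminus B_{r_2}}|\nabla d|^2\le2\eps_1$, where $r_1$ is small. Then on $A_r=B_{2r}\setminus B_r$, for $2r_2\le r\le r_1/4$,
\[
\|\nabla d\|_{L^2(A_r)}+r\|\nabla^2d\|_{L^2(A_r)}\le C\big((r/r_1)^{3\kappa}+(r_2/r)^{3\kappa}\big).
\]
\end{lemma}

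\begin{proof}
Identify the annulus with $[0,L]\times\Sp^1$, and let $g(s)$ be the $L^2$ norm of $\nabla d$ on $[s,s+1]\times\Sp^1$. We claim that for some $\ell$ and $\eps_1$,
\[
g(s)\le\tfrac12\sup_{|t-s|\le\ell}g(t)+e^{-s/4}\qquad(\ell\le s\le L-\ell-1).
\]
Otherwise there are counterexamples at points $s_\nu$, with $\ell_\nu\to\infty$ and $\eps_1\to0$. Translate $s_\nu$ to $0$, subtract a constant in a chart, and divide by $g(s_\nu)\ge e^{-s_\nu/4}$. The error in the equation and the quantity $\cH$ then tend to zero. By \eqref{ereg} we obtain a nonconstant solution of $\cL w=0$ on the whole cylinder, with at most linear growth and with $\cH=0$ for the linearized energy.

This solution is some $Z(\mathsf c)$, so $w_s$ is constant. Testing the equation with $w$ over a unit cylinder gives $2\int\mathsf W\,d\theta=\int w_s\cdot\mathsf W_{w_s}\,d\theta$. Hence $\cH=-\int\mathsf W\,d\theta<0$, a contradiction.

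Choose $\kappa$ so small that $e^{3\kappa\ell}\le3/2$. The supremum $A$ of $g(s)/(e^{-3\kappa s}+e^{-3\kappa(L-s)})$ then satisfies $A\le\max(C,\frac34A+1)$. The bound on second derivatives follows from \eqref{ereg}.
\end{proof}

\begin{lemma}\label{tree}
Let $d_\nu\in H^2(\T^2,\Sp^2)$ have bounded energy and $\|h(d_\nu)\|\to0$. Along a subsequence there is a finite rooted tree, with a center $x_v$ and a scale $r_v$ depending on $\nu$ at each vertex $v$, such that:
\begin{itemize}
\item[(i)] the root has scale $1$, and the maps $d_\nu(x_v+r_v\,\cdot)$ converge strongly in $H^2_{\rm loc}$ away from finitely many points, one for each child $v'$ of $v$;
\item[(ii)] for each child, $r_{v'}/r_v\to0$, the ratio $(x_{v'}-x_v)/r_v$ tends to the corresponding point, and $\int|\nabla d_\nu|^2\le2\eps_1$ on $B_{cr_v}(x_{v'})\setminus B_{r_{v'}}(x_{v'})$ for some $c>0$.
\end{itemize}
The limit at the root is a smooth equilibrium on $\T^2$.
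\end{lemma}

\begin{proof}
At a given vertex, pass to a weak limit of the rescaled measures $|\nabla d_\nu|^2dx$. By \eqref{ereg}, convergence is strong away from the atoms of mass at least $\eps_0$. Around an atom of mass $m$, choose a closed ball of limit mass less than $m+\eps_1$. Inside it, choose a smallest ball that carries mass $m-\eps_1$ for $d_\nu$. This ball defines the child, and (ii) holds. By minimality, every atom at the child has mass at most $m-\eps_1$. So the construction terminates.

Passing to the limit in Lemma \ref{decay}, we see that the limit at the root has gradient in $L^p$ for some $p>2$. It is thus a H\"older continuous weak solution on all of $\T^2$, and hence smooth by elliptic regularity.
\end{proof}

\begin{proof}[Proof of Proposition \ref{reduce}]
We construct a countable family of functions $F$. We show that every sequence $d_\nu$ with $E(d_\nu)\le E_0$ and $\|h(d_\nu)\|\le\eps_\nu\to0$ has a subsequence satisfying \eqref{approx} with one fixed $F$ and one fixed integer $C$. This suffices. Indeed, if the proposition were false, we could enumerate the pairs $(F,C)$ and choose $d_\nu$ and $\eps_\nu\le1/\nu$ for which the first $\nu$ pairs fail.

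Fix finitely many base points $q_0$, with their charts, matrices and radii from \S4, such that the balls $|q-q_0|<\rho_0/2$ cover $\Sp^2$. Take a sequence as above, apply Lemma \ref{tree}, and drop the index $\nu$.

\emph{Step 1: coordinates.} For an edge $e=(v,v')$, the values of $d$ in the middle of the annulus converge along a subsequence. Choose a base point accordingly, with matrix $M_e$. For a small rational $\delta$, the \emph{neck} of $e$ is
\[
x=x_{v'}+\delta r_ve^{-s}M_e(\cos\theta,\sin\theta),\qquad0\le s\le L_e,\qquad e^{-L_e}=\frac{r_{v'}}{\delta^2r_v}.
\]
Let $q_e$ be the value of $d$ at $(L_e/2,0)$. By Lemma \ref{decay}, on the unit cylinders in $[-2,L_e+2]\times\Sp^1$,
\begin{equation}\label{close}
\|d-q_e\|_{H^2}\le C\delta^{3\kappa}\big(e^{-3\kappa s}+e^{-3\kappa(L_e-s)}\big).
\end{equation}
We fix $\delta$ so small that these pieces are disjoint and that the smallness conditions below hold.

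The complement of the necks consists of one \emph{thick piece} for each vertex $v$. In the rescaled coordinates it is the torus or a fixed ellipse, with elliptical holes centered at the points $p_e=(x_{v'}-x_v)/r_v$. We identify it with a reference domain $\Omega_v$ whose holes are centered at nearby rational points $p_e^0$. For this we use the map $X\mapsto X+\sum\chi_e(X)(p_e-p_e^0)$, where the cutoffs $\chi_e$ have disjoint supports, equal $1$ on the holes and their collars $-2\le s\le0$, and vanish on the outer collar. The tree, the base points, $\delta$ and the $p_e^0$ form the \emph{type}. There are countably many types.

\emph{Step 2: the matching equations.} For a fixed type, consider configurations
\[
y=\big((d_v),(p_e),(q_e),(\mathsf c_e)\big),\qquad d_v\in H^2(\Omega_v,\Sp^2).
\]
We require $p_e$ to be near $p_e^0$, $\mathsf c_e$ to be small, and the maps $d_v$ to be $H^2$-close to $q_e$ on the collars. These configurations form a separable analytic Hilbert manifold.

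On the collar $-2\le s\le0$ put $\tilde w=\chi(s)(d_v-q_e)$, where $\chi=0$ near $-2$ and $\chi=1$ for $s\ge-1$. Define
\[
f_-=\one_{[-2,-1]}\cL\tilde w+\one_{[-1,0]}Q(\tilde w).
\]
Define $f_+$ in the same way at the other end, and let $z_e=(\mathsf c_e,f_-,f_+)$. The configurations are restricted so that $\|z_e\|<\rho/2$. Given output maps $N=(N_e)$, let $\mathcal R(y,N)$ consist of the molecular fields of the $d_v$ in $L^2(\Omega_v)$, the mismatches
\[
\tilde w-G_+f_--N_{e,-}(q_e,z_e)\ \in H^2([-1,0]\times\Sp^1),
\]
and the corresponding mismatches at the other ends. The map $\mathcal R$ is analytic. Write $N(L)$ for the collection of the true output maps $N_{L_e}$.

Our map $d$ defines a configuration $y$ as follows. The cut-off function $\tilde w=\chi\,(d-q_e)$ is defined along the whole neck, and \eqref{centre} determines $\mathsf c_e$ so that $\tilde w$ satisfies \eqref{neck} up to the contribution of $h$. This contribution has weighted norm at most $C\eps$. Hence, if $w$ is the exact solution with data $z_e$,
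\begin{equation}\label{resid}
\|\tilde w-w\|\le C\eps,\qquad\|\mathcal R(y,N(L))\|\le C\eps .
\end{equation}
By \eqref{close}, $|\mathsf c_e|\le Ce^{-\kappa L_e/2}\to0$. By Lemma \ref{tree}, the configurations of our sequence converge, and their limit is a zero of $\mathcal R(\cdot,N(\infty))$.

\emph{Step 3: reduction to finitely many parameters.} At any zero $y^*$ of $\mathcal R(\cdot,N(\infty))$, the derivative $D_y\mathcal R$ has finite dimensional kernel and closed range. Indeed, modulo compact terms, interior elliptic estimates control a variation of $d_v$ in $H^2$ outside the unit collars adjacent to the necks. On those collars the variation is controlled by the mismatch and by the variations of $f_\pm$. The latter depend on the unit collars only through $Q$, whose derivative is small, so this dependence can be absorbed.

Let $\Pi$ be the orthogonal projection onto the range. In a chart at $y^*$, let $\xi(y)$ be the component of $y$ in the kernel. The analytic implicit function theorem solves $\Pi\mathcal R=0$, $\xi(y)=\xi$, by an analytic map $\hat y(\xi,N)$. For $(y,N)$ near $(y^*,N(\infty))$,
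\begin{equation}\label{near}
\|y-\hat y(\xi(y),N)\|\le C\|\mathcal R(y,N)\| .
\end{equation}
By separability, countably many such neighborhoods of points $y^*$ cover the zero set. Our sequence eventually lies in one of them.

For $(\xi,L)$ in a suitable box, build a map $\hat d$ from $\hat y(\xi,N(L))$. On each neck it is the exact solution $q_e+w$. On each thick piece it is $d_v$, interpolated in the chart on the unit collars so that it equals $q_e+w$ near the neck. Let $F(\xi,L)$ be the energy of $\hat d$. This defines our countable family.

\emph{Step 4: the estimates.} Regard $\hat d$ as a map on the surface glued from the $\Omega_v$ and the cylinders $[0,L_e]\times\Sp^1$. For fixed $L$, the energy is a function $\mathbf E$ of the map and of the $p_e$. We measure maps by $\|\nabla\phi\|_{L^2}+\|\phi\|_{L^\infty}$, and extend $\mathbf E$ to nearby $\R^3$-valued maps by radial projection. The second derivative of $\mathbf E$ is then bounded, uniformly in $L$.

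Since $\hat d$ is an exact solution on the necks, $\cH_e=\cH(\hat d;s)$ is constant on each neck. Evaluating it in the middle gives $\cH_e=O(e^{-\kappa L_e})$. The first variation of the energy of a neck consists of boundary terms and of $\cH_e\,dL_e$. Hence, for any partial derivative $\partial$,
\begin{equation}\label{dF}
\partial F=D\mathbf E(\hat d)[\phi,\partial p]+\sum_e\cH_e\,\partial L_e .
\end{equation}
Here $\phi=\partial\hat d$ on the thick pieces, and $\phi$ is any tangent extension on the necks. The right side can be computed from the thick pieces and their boundary traces. It is thus an analytic function of $\xi$, the $N_{L_e}$ and their derivatives in $L_e$. By Proposition \ref{neckprop}, it belongs to $\mathcal A$. We can choose the extension so that $(\phi,\partial p)$ is bounded when $\partial=\partial_{\xi_i}$, and is $O(e^{-cL_e})$ when $\partial=\partial_{L_e}$. So $F$ satisfies the hypotheses of Corollary \ref{valley}.

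Now take $\xi=\xi(y)$ and the lengths $L$ belonging to $d$. By \eqref{resid} and \eqref{near}, the map $\hat d$ and its positions $p_e$ are within $C\eps$ of those of $d$. On the necks this holds up to a constant of size $C\eps$ in the weighted norm, and therefore in our norm uniformly in $L$.

The derivative of $\mathbf E$ at $d$ is $O(\eps)$. A tangent variation $\phi$ contributes $-\int h\cdot\phi$. A variation of $p_e$ is an inner variation of $d$ by a bounded vector field $V$, and contributes $\pm\int h\cdot(V\cdot\nabla d)$. Taylor's formula now gives
\[
|F-E(d)|\le C\eps^2,\qquad\|D\mathbf E(\hat d)\|\le C\eps .
\]
On the middle unit cylinder of a neck, both gradients are $O(e^{-\kappa L_e/2})$ and their difference is $O(\eps e^{-\kappa L_e/2})$. Together with \eqref{poho}, this gives $|\cH_e|\le C\eps e^{-\kappa L_e}$. By \eqref{dF},
\[
|\partial_\xi F|\le C\eps,\qquad|\partial_{L_e}F|\le C\eps e^{-cL_e},
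\]
and \eqref{approx} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{KL}]
Apply Proposition \ref{reduce} at the level $E_0+1$, and decrease $\eps_*$ if necessary. Let $d$, $e$ and $\eps\le\eps_*$ be as in the theorem. For one of the finitely many functions $F$, at some point of its box, $|e-F|\le C\eps^2$ and $|\nabla F|\le C\eps$. Write $e-F=\xi_+^2-\xi_-^2$ with $|\xi_\pm|\le C\eps\le1$. At the resulting point $\tilde F=e$ and $|\nabla\tilde F|\le C\eps$. Corollary \ref{valley} gives $C\eps\,\psi_F(e)\ge1$. Thus
\[
\psi=\eps_*^{-1}+C\sum_F\psi_F
\]
has the required properties, the constant term covering the case $\eps>\eps_*$.
\end{proof}

\end{document}
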